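\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\G{\mathrm{G}}
\def\T{\mathrm{T}}
\def\H{\mathcal{H}}
\def\V{\mathcal{V}}
\def\K{\mathcal{K}}
\def\A{\mathcal{A}}
\def\la{\langle}
\def\ra{\rangle}
\def\nt{\nabla^\tau}
\def\f{\varphi}
\def\hol{\mathfrak{hol}}
\def\so{\mathfrak{so}}
\def\su{\mathfrak{su}}
\def\sp{\mathfrak{sp}}
\def\spin{\mathfrak{spin}}
\def\uu{\mathfrak{u}}
\def\gg{\mathfrak{g}}
\def\hh{\mathfrak{h}}
\def\kk{\mathfrak{k}}
\def\mm{\mathfrak{m}}
\def\bb{\mathfrak{b}}
\def\cc{\mathfrak{c}}
\def\zz{\mathfrak{z}}
\def\ft{\mathfrak{t}}
\def\Ad{\mathrm{Ad}}
\def\Id{\mathrm{id}}
\def\Spin{\mathrm{Spin}}
\def\SU{\mathrm{SU}}
\def\Re{\mathrm{Re}}
\def\cyc{\mathop{\mathfrak{S}}}

\newtheorem{epr}{Proposition}[section]
\newtheorem{ath}[epr]{Theorem}
\newtheorem{elem}[epr]{Lemma}
\newtheorem{ecor}[epr]{Corollary}
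\theoremstyle{definition}
\newtheorem{ede}[epr]{Definition}
\newtheorem{ere}[epr]{Remark}

\title[Parallel skew-symmetric torsion]{Parallel skew-symmetric torsion with holonomy in $\mathrm{G}_2$, in $\mathrm{Spin}(7)$, or arbitrary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give the complete local list of Riemannian manifolds of dimension $7$ and $8$ carrying a metric connection with parallel skew-symmetric torsion and holonomy in $\G_2$, respectively $\Spin(7)$. The naturally reductive spaces, left aside in the $\G_2$ classification of Moroianu and Semmelmann, are included. We then drop all assumptions on dimension and holonomy. Apart from four classical types of direct factors, every geometry with parallel skew-symmetric torsion is locally an explicit bundle with naturally reductive fibre over a product of K\"ahler and quaternion-K\"ahler manifolds.
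\end{abstract}

\maketitle

\section{Introduction}

Sasaki manifolds, nearly K\"ahler manifolds, nearly parallel $\G_2$-manifolds and naturally reductive spaces share a common feature. Each of them carries a $3$-form $\tau$ which is parallel for the metric connection $\nt:=\nabla^g+\tau$. A connected Riemannian manifold $(M,g)$ with such a form is a \emph{geometry with parallel skew-symmetric torsion}, in this paper simply a \emph{geometry}. We write $\hol$ for the holonomy algebra of $\nt$. In dimensions $7$ and $8$ the inclusions $\hol\subset\gg_2$ and $\hol\subset\spin(7)$ express the local existence of a parallel spinor, which is one of the Strominger equations \cite{FI02}.

Geometries with irreducible holonomy were classified by Cleyton and Swann \cite{CS04}, with a complement in \cite{MS24}. In the reducible case, Cleyton, Moroianu and Semmelmann \cite{CMS21} constructed a local submersion with naturally reductive fibres. They encoded it in a principal bundle with parallel curvature, and classified the geometries whose fibres are spanned by parallel vector fields. Moroianu and Schwahn extended the submersion construction \cite{MS24} and recently settled the case $d\tau=0$ \cite{MS26}.

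For holonomy in $\G_2$, Friedrich \cite{F07} treated cocalibrated structures with non-abelian holonomy. Moroianu and Semmelmann \cite[Thm.~1.1]{MSe25} removed these two assumptions and obtained a list of all cases in which the curvature $R^\tau$ is not parallel. They point out two remaining problems. It was not known which of the naturally reductive $7$-manifolds, classified by Storm \cite{S20}, have holonomy in $\gg_2$. Moreover, a classification without holonomy assumption was considered out of reach. For $\Spin(7)$, Puhle \cite{P09} studied the case where the stabilizer of $\tau$ in $\spin(7)$ is non-abelian.

We address both problems, and the general $\Spin(7)$ case. The statements use the following construction (see Section~\ref{s3}). Let $(N,g^N,\sigma)$ be a geometry and let $\gamma_1,\dots,\gamma_q$ be parallel $2$-forms which commute as endomorphisms and annihilate $\sigma$. The \emph{extension} $N(\gamma_1,\dots,\gamma_q)$ is the local $\R^q$-bundle over $N$ with connection forms $\xi_a$, where
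\begin{equation}\label{ext}
d\xi_a=2\gamma_a,\qquad g=g^N+\sum_a\xi_a^2,\qquad\tau=\sigma+\sum_a\xi_a\wedge\gamma_a .
\end{equation}
We call it a \emph{K\"ahler--Einstein extension of type $(m,q)$} if $\sigma=0$, $N$ is a product of K\"ahler manifolds $(N_j,g_j,\omega_j)$ of complex dimensions $m_j$ with $\sum m_j=m$, and there are vectors $c_j=(c_{ja})\in\R^q$ such that
\begin{equation}\label{KE}
\gamma_a=\sum_jc_{ja}\,\omega_j,\qquad \mathrm{Ric}^{N_j}=4\Big\la c_j,\sum_im_ic_i\Big\ra\, g_j .
\end{equation}
Strict nearly K\"ahler $6$-manifolds are called \emph{Gray manifolds}. These and the $3$-$(\alpha,\delta)$-Sasaki manifolds are always endowed with their canonical torsion.

\begin{ath}\label{g2}
A $7$-dimensional geometry with $\hol\subset\gg_2$ is locally isomorphic to one of the following:
\begin{enumerate}
\item a manifold with a torsion-free $\G_2$-structure, and $\tau=0$;
\item a nearly parallel $\G_2$-manifold $(M,\f)$, and $\tau=\lambda\f$ with $\lambda\in\R^*$;
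\item a $3$-$(\alpha,\delta)$-Sasaki manifold;
\item a K\"ahler--Einstein extension of type $(3,1)$;
\item the product of $\R$ with a K\"ahler--Einstein extension of type $(2,2)$;
\item an extension $N(\gamma)$ of a Gray manifold, where either
\begin{enumerate}
\item $N$ is arbitrary and $\gamma=0$, or
\item $N$ is the twistor space of an anti-self-dual Einstein $4$-manifold of positive scalar curvature and $\gamma\in\R(\omega_\H-2\omega_\V)$, or
\item $N$ is the flag manifold $F=\SU(3)/T^2$ and $\gamma=c_1\omega_1+c_2\omega_2+c_3\omega_3$ with $c_1+c_2+c_3=0$;
\end{enumerate}
\item the product $\R\times N_p$, $p\in\R^4$, where $N_p$ is defined by \eqref{Np}.
\end{enumerate}
Conversely, each of these geometries locally carries a $\nt$-parallel $\G_2$-structure compatible with $g$.
\end{ath}

In (6), $\omega_\H,\omega_\V$ and $\omega_1,\omega_2,\omega_3$ are the components of the fundamental form along the twistor splitting and along the three root planes. The cases overlap. The next statement answers the first problem above.

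\begin{ecor}\label{AS}
Up to local isomorphism and scaling, the $7$-dimensional geometries with $\hol\subset\gg_2$ and $\nt R^\tau=0$ are:
\begin{itemize}
\item the nearly parallel spaces $\Spin(7)/\G_2$ and $\mathrm{SO}(5)/\mathrm{SO}_{ir}(3)$;
\item those in {\rm(3)} fibring over $S^4$, $\C\mathrm P^2$, $\R^4$, $\R\mathrm H^4$ or $\C\mathrm H^2$;
\item those in {\rm(4)} and {\rm(5)} for which all $N_j$ are locally symmetric;
\item those in {\rm(6)} for which $N$ is $S^6$, $S^3\times S^3$, $\C\mathrm P^3$ or $F$, with its homogeneous Gray structure;
\item all those in {\rm(7)}.
\end{itemize}
\end{ecor}

\begin{ath}\label{spin7}
An $8$-dimensional geometry with $\hol\subset\spin(7)$ is locally isomorphic to one of the following:
\begin{enumerate}
\item a manifold with a torsion-free $\Spin(7)$-structure, and $\tau=0$;
\item the product of $\R$ with a geometry from Theorem~\ref{g2};
\item a K\"ahler--Einstein extension of type $(3,2)$;
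\item an extension $F(\gamma_1,\gamma_2)$ with $\gamma_1,\gamma_2$ as in Theorem~\ref{g2}\,{\rm(6)(c)};
\item an extension $S(\eta)$, where $S$ is a $3$-$(\alpha,\delta)$-Sasaki $7$-manifold over $\C\mathrm P^2$, $\C^2$ or $\C\mathrm H^2$, and $\eta$ is a constant multiple of the K\"ahler form of the base, oriented so that this form is anti-self-dual.
\end{enumerate}
Conversely, each of these geometries locally carries a $\nt$-parallel $\Spin(7)$-structure compatible with $g$.
\end{ath}

The proof also removes the naturally reductive exception from the $\SU(3)$ classification \cite[Thm.~1.3]{MSe25}, see Remark~\ref{su3}.

Our last result concerns the second problem. Let $\gg$ be a Lie algebra with an invariant non-degenerate symmetric form $B$, and $\kk$ a subalgebra such that $B$ is positive definite on $\kk^\perp$. Let $N=N_1\times\dots\times N_r$, $r\ge0$, be a product of K\"ahler and quaternion-K\"ahler manifolds. Choose an epimorphism $\rho_j:\gg\to\uu(1)$ for each K\"ahler factor and $\rho_j:\gg\to\sp(1)$ for each quaternionic factor, the latter with pairwise distinct kernels. The only compatibility condition is that $B$ and $\rho_j$ prescribe the scalar curvature of each quaternionic factor. From these data we construct in \S\ref{tw}, by the explicit formula \eqref{twisted}, a geometry $N\times_\rho G/K$ which we call a \emph{twisted product}.

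\begin{ath}\label{general}
Every geometry with parallel skew-symmetric torsion is locally isomorphic to a product of geometries of the following types:
\begin{enumerate}
\item Riemannian manifolds with $\tau=0$;
\item oriented Riemannian $3$-manifolds with $\tau$ a constant multiple of the volume form;
\item Gray manifolds;
\item nearly parallel $\G_2$-manifolds;
\item twisted products $N\times_\rho G/K$.
\end{enumerate}
Conversely, all these products have parallel skew-symmetric torsion.
\end{ath}

\begin{ere}
All statements are local, and we do not classify the classical building blocks, such as K\"ahler--Einstein or nearly parallel $\G_2$-manifolds. In Theorem~\ref{general} the triple $(\gg,B,\kk)$ is also part of the input. Such triples describe the naturally reductive spaces \cite{K56}, whose structure is analysed in \cite{S19}. Compared with \cite{CMS21}, the new point is that the base and the bundle over it are determined, with no condition on the fibre.
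\end{ere}

The paper is organized as follows. Section~\ref{s2} fixes conventions and recalls the results we quote. Section~\ref{s3} studies extensions, building on \cite[\S\S3--4]{MSe25}. In Section~\ref{s4} we show that a $\Spin(7)$ geometry with $\tau\ne0$ has holonomy in $\gg_2$. Sections~\ref{s5}--\ref{s7} then treat dimensions $7$ and $8$ together, according to the number of parallel vector fields. Section~\ref{s8}, which uses only \S\ref{s2} and Lemma~\ref{basic}, contains the proof of Theorem~\ref{general}.

\section{Preliminaries}\label{s2}

\subsection{Multilinear algebra}
On a Euclidean space $V$ we identify $\Lambda^2V$ with $\so(V)$ by $\la A,X\wedge Y\ra=\la AX,Y\ra$, and write $A_*$ for the action of $A$ on tensors. If $J$ is a complex structure, $J_*$ is injective on forms of odd degree. Symmetric endomorphisms of $\Lambda^2V$ with image in a subalgebra $\hh$ are viewed as elements of $S^2\hh$. The Bianchi map is given by $b(A\otimes A)=A\wedge A$, and $\K(\hh):=S^2\hh\cap\ker b$. For a $3$-form $\tau$ we put $\tau_X:=X\lrcorner\tau$ and
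$$Q(\tau):=\sum_i\tau_{e_i}\wedge\tau_{e_i},\qquad\text{so that}\qquad Q(\tau)(X,Y,Z,W)=2\cyc_{XYZ}\la\tau_XY,\tau_ZW\ra .$$

In formulas involving three indices, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. We abbreviate $\xi_j\wedge\xi_k$ to $\xi_{jk}$. A non-zero triple $\beta_i\in\Lambda^+\R^4$ with $[\beta_i,\beta_j]=-2\beta_k$ is called \emph{standard}. It consists of complex structures with $\beta_i\beta_j=-\beta_k$.

\subsection{Metric connections with parallel skew-symmetric torsion}
The torsion of $\nt$ is $T(X,Y)=2\tau_XY$. Its curvature $R=R^\tau$, defined by $R(X\wedge Y)=[\nt_X,\nt_Y]-\nt_{[X,Y]}$, satisfies
\begin{equation}\label{bianchi}
R\in S^2\hol,\qquad b(R)=4Q(\tau),\qquad\cyc_{XYZ}(\nt_XR)(Y\wedge Z)=0 .
\end{equation}
For the first two relations see \cite[\S2.1]{CMS21}. In the second Bianchi identity the torsion term vanishes, because $R$ is symmetric and its values annihilate $\tau$.

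A geometry is \emph{decomposable} if $\T M=T_1\oplus T_2$ is a non-trivial parallel orthogonal splitting with $\tau\in\Lambda^3T_1\oplus\Lambda^3T_2$. It is then locally a product of geometries \cite[Lemma 3.2]{CMS21}.

More generally, let $\T M=\V\oplus\H$ be a parallel orthogonal splitting with $\tau(\V,\V,\H)=0$. By \cite[\S3]{CMS21} and \cite[\S3]{MS24}, $\V$ is the vertical distribution of a local Riemannian submersion onto a geometry $(N,g^N,\sigma)$, and $\sigma$ lifts to the horizontal part of $\tau$. For horizontal lifts and $U\in\V$ one has
\begin{equation}\label{sub}
\nt_{\tilde X}\tilde Y=\widetilde{\nabla^\sigma_XY},\qquad\nt_U\tilde Y=2\tau_U\tilde Y .
\end{equation}
Hence \emph{a horizontal tensor annihilated by all $\tau_U$ is parallel if and only if it is the lift of a parallel tensor on $N$}.

Finally, let $\hh\subset\so(V)$, and let $\tau\in\Lambda^3V$ and $R\in S^2\hh$ be $\hh$-invariant with $b(R)=4Q(\tau)$. Nomizu's bracket
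\begin{equation}\label{nomizu}
[A,X]=AX,\qquad[X,Y]=-R(X\wedge Y)-2\tau_XY\qquad(A\in\hh,\ X,Y\in V)
\end{equation}
makes $\hh\oplus V$ a Lie algebra. It defines a locally homogeneous geometry with torsion form $\tau$ and parallel curvature $R$. A geometry with parallel curvature is locally determined by $(g,\tau,R)$ at one point \cite[Ch.~VI, \S7]{KN}.

\subsection{Subalgebras of $\gg_2$}\label{subalg}
Write $\R^7=\V\oplus\H$, with an orthonormal basis $\xi_1,\xi_2,\xi_3$ of $\V$ and a standard triple $\beta_i\in\Lambda^+\H$. The algebra $\gg_2$ is the stabilizer of
\begin{equation}\label{phi}
\f=\xi_{123}+\sum_i\xi_i\wedge\beta_i .
\end{equation}
The stabilizer of $\V$ in $\gg_2$ is $\su(2)\oplus\su_c(2)$, where $\su(2)=\Lambda^-\H$ and $\su_c(2)$ is spanned by the forms $C_i:=\beta_i-2\xi_{jk}$. The stabilizer of one unit vector is $\su(3)$, and that of two orthonormal vectors is $\su(2)$. By Dynkin's classification (see \cite[\S2]{F07}), a subalgebra $\hh\subset\gg_2$ without non-zero fixed vector is conjugate to $\gg_2$, to the irreducible $\so_{ir}(3)$, or to an algebra between $\su_c(2)$ and $\su(2)\oplus\su_c(2)$. The first two fix no $2$-form, and only the multiples of $\f$ among $3$-forms.

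\subsection{Special geometries}\label{special}
A Gray manifold is the same as a $6$-dimensional geometry $(N,g,\sigma)$ with a parallel orthogonal almost complex structure for which $\sigma$ is non-zero of type $(3,0)+(0,3)$. A nearly parallel $\G_2$-manifold is the same as a geometry whose torsion form is a non-zero multiple of a $\G_2$-form compatible with $g$. We use two results of \cite[\S1]{MS24}, the first of which extends \cite{BM01}.
\begin{itemize}
\item A Gray manifold with $\hol\ne\su(3)$ is locally either $S^3\times S^3$, with $\hol=\so(3)$, or the twistor space of an anti-self-dual Einstein $4$-manifold of positive scalar curvature. In the latter case the twistor splitting is parallel.
\item A nearly parallel $\G_2$-manifold with $\hol\neq\gg_2$ is locally either $\mathrm{SO}(5)/\mathrm{SO}_{ir}(3)$ or $3$-$(\alpha,\delta)$-Sasaki.
\end{itemize}

A $7$-manifold is \emph{$3$-$(\alpha,\delta)$-Sasaki}, $\alpha\ne0$, if it has orthonormal Killing fields $\xi_1,\xi_2,\xi_3$ and a standard triple $\beta_i$ on their orthogonal complement $\H$ with
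$$d\xi_i=2\alpha\beta_i-2\delta\,\xi_{jk}.$$
The canonical torsion form $\tau=(\delta-4\alpha)\xi_{123}+\alpha\sum\xi_i\wedge\beta_i$ is parallel, and so are $\H$ and the form \eqref{phi} \cite[\S\S4.4--4.5]{AD20}. The base of the submersion along the $\xi_i$ is Einstein with $W^+=0$ \cite{ADS21}.

Lastly, let $\so(3)\subset\su(3)$ act diagonally on $\R^3\oplus\R^3$, with bases $e_i$ and $f_i$. It is spanned by $A_i=e_{jk}+f_{jk}$. Its invariant $3$-forms are the forms $\sigma_p$, $p\in\R^4$, below:
\begin{equation}\label{Np}
\begin{split}
\sigma_p&=p_0\,e_{123}+p_1\sum e_{jk}\wedge f_i+p_2\sum e_i\wedge f_{jk}+p_3\,f_{123},\\
R_p&=4(p_0p_2+p_1p_3-p_1^2-p_2^2)\sum A_i\otimes A_i .
\end{split}
\end{equation}
From $e_1\lrcorner\sigma_p=p_0e_{23}+p_1(e_2\wedge f_3-e_3\wedge f_2)+p_2f_{23}$ and its analogues we get
$$Q(\sigma_p)=2(p_0p_2+p_1p_3-p_1^2-p_2^2)\sum e_{jk}\wedge f_{jk}.$$
Since $A_i\wedge A_l=*e_i\wedge *f_l+*e_l\wedge *f_i$, with $*$ the Hodge operator of $\R^3$, the map $b$ is injective on $S^2\so(3)$. So $R_p$ is the only element of $S^2\so(3)$ with $b(R_p)=4Q(\sigma_p)$. We denote by $N_p$ the geometry given by \eqref{nomizu}. These spaces occur in the $6$-dimensional classification of Agricola, Ferreira and Friedrich \cite{AFF15}.

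\section{$\nt$-parallel vector fields}\label{s3}

We start with some facts from \cite[\S3]{MSe25}.

\begin{elem}\label{basic}
For any $3$-form $\tau$, a $\nt$-parallel $2$-form $\beta$ satisfies $d\beta=2\beta_*\tau$, and a $\nt$-parallel vector field $\xi$ is Killing with $d\xi=2\tau_\xi$. If $\tau$ is parallel too, then $(\tau_\xi)_*\tau=0$.
\end{elem}

In particular, the forms $\gamma_a$ used to define an extension are closed. So \eqref{ext} makes sense locally on $\R^q\times N$, with $\xi_a=dt_a+\zeta_a$ and $d\zeta_a=2\gamma_a$. We omit pull-backs from the notation.

\begin{elem}\label{extension}
An extension $N(\gamma_1,\dots,\gamma_q)$ is a geometry, the $\xi_a$ are parallel, and
\begin{equation}\label{curv}
R^\tau=R^\sigma+4\sum_a\gamma_a\otimes\gamma_a .
\end{equation}
Conversely, a geometry with orthonormal parallel vector fields $\xi_1,\dots,\xi_q$ satisfying $\tau(\xi_a,\xi_b,\cdot)=0$ is locally an extension, with $\gamma_a=\tau_{\xi_a}$.
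\end{elem}
\begin{proof}
The vector field $\partial/\partial t_a$ is Killing and dual to $\xi_a$, so $\nabla^g\xi_a=\gamma_a$, that is, $\nt\xi_a=0$. O'Neill's formulas give \eqref{sub}. Thus on the horizontal bundle $\nt=\nabla^\sigma+2\sum\xi_a\otimes\gamma_a$. As the $\gamma_a$ are parallel, commute and annihilate $\sigma$, this yields $\nt\tau=0$ and \eqref{curv}.

Conversely, write $\tau=\sigma+\sum\xi_a\wedge\gamma_a$ with $\sigma$ and $\gamma_a$ horizontal. The equations $(\gamma_a)_*\tau=0$ say that $[\gamma_a,\gamma_b]=0$ and $(\gamma_a)_*\sigma=0$. By \eqref{sub} the $\gamma_a$ descend to parallel forms on the base. If $d\zeta_a=2\gamma_a$ there, the closed forms $\xi_a-\zeta_a$ provide the coordinates $t_a$.
\end{proof}

\begin{elem}\label{kahler}
Let $(N,J,\omega)$ be K\"ahler of complex dimension $m$, let $\sigma=0$, and let the $\gamma_a$ be of type $(1,1)$. The extension has $\hol\subset\su(m)$, with respect to $J$, if and only if it is locally a K\"ahler--Einstein extension of type $(m,q)$.
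\end{elem}
\begin{proof}
The joint eigenspaces of the commuting parallel symmetric endomorphisms $J\gamma_a$ split $N$ locally into K\"ahler factors $N_j$, with $\gamma_a=\sum c_{ja}\omega_j$. The form $\omega$ lifts to a parallel form, so $\hol\subset\uu(m)$. By the symmetry of $R^\tau$, the inclusion $\hol\subset\su(m)$ is equivalent to $R^\tau(\omega)=0$. Now $-R^N(\omega)$ is the Ricci form and $\la\omega_j,\omega\ra=m_j$. So \eqref{curv} turns this equation into \eqref{KE}.
\end{proof}

\begin{elem}\label{gray}
Let $N$ be a Gray manifold. Every extension by forms $\gamma_a$ of type $(1,1)$ has $\hol\subset\su(3)$. If the $\gamma_a$ do not all vanish, then locally they are all as in Theorem~\ref{g2}\,{\rm(6)(b)}, or all as in {\rm(6)(c)}. Conversely, the forms in {\rm(6)(b)} and {\rm(6)(c)} define extensions.
\end{elem}
\begin{proof}
A $(1,1)$-form annihilates $\sigma$ exactly when it lies in $\su(3)$. Then $\omega$ and $\sigma$ lift to parallel forms, which gives the first claim. The last one holds because the splittings in (6)(b) and (6)(c) are parallel.

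The holonomy algebra $\hh\subset\su(3)$ of $N$ commutes with the $\gamma_a$. Suppose first that $\hh$ is not abelian. Then $\su(2)\subset\hh\subset\uu(2)$, so $N$ is a twistor space by \S\ref{special}. The centralizer of $\hh$ in $\su(3)$ is a line, necessarily spanned by $\omega_\H-2\omega_\V$.

If $\hh$ is abelian, then $\hh$ and the $\gamma_a$ lie in a Cartan subalgebra $\ft=\{\sum c_j\omega_j\mid\sum c_j=0\}$. On the symmetric square of $\mathrm{span}(\omega_j)$, the kernel of $b$ is spanned by the $\omega_j\otimes\omega_j$, and it meets $S^2\ft$ trivially. By \eqref{bianchi}, $R^\sigma$ is therefore parallel and determined by $\sigma$ and $\ft$. The diagonal torus of $\mathrm U(3)$ is transitive on the forms of type $(3,0)+(0,3)$ of a given norm. Hence $N$ is locally isomorphic to $F$, suitably scaled.
\end{proof}

\section{$\Spin(7)$-structures with torsion}\label{s4}

\begin{epr}\label{reduction}
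If an $8$-dimensional geometry has $\hol\subset\spin(7)$ and $\tau\ne0$, then $\hol$ fixes a non-zero vector, and is thus contained in $\gg_2$.
\end{epr}

In particular the algebra $\R\oplus\su(2)\not\subset\gg_2$, which passes the algebraic tests of \cite[\S5]{P09}, does not occur as a holonomy algebra when $\tau\neq0$.

\begin{proof}
The tangent space $V$ is the spin representation, with weights $\frac12(\pm x_1\pm x_2\pm x_3)$. Let $\ft$ be a Cartan subalgebra of $\hol$. If some weight vanishes on $\ft$, we may assume that $x_1+x_2+x_3=0$ on $\ft$. The weights of $V$ are then $0,0,\pm x_1,\pm x_2,\pm x_3$. These are the weights of $\R\oplus\R^7$, where $\R^7$ is the vector representation. The two $\hol$-modules are thus isomorphic, and we are done.

Assume now, for a contradiction, that no weight vanishes on $\ft$. Every $A\in\spin(7)$ can be written as $\sum\lambda_j\omega_j$, where $0\le\lambda_1\le\dots\le\lambda_4$ and the $\omega_j$ are the area forms of orthogonal planes $P_j$. The form of the weights shows that
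\begin{equation}\label{lambda}
\lambda_4=\lambda_2+\lambda_3\pm\lambda_1 .
\end{equation}
In particular, $\spin(7)$ contains no element of rank $2$. It follows that $\ker\tau$ is not a plane. Otherwise $M$ would split off a surface whose curvature lies in $\spin(7)$, hence vanishes, and $\hol$ would fix a vector.

Take any invertible $A\in\ft$, and let $z_j$ be the $(1,0)$-form of $P_j$. Since $A_*\tau=0$, the form $\tau$ is a sum of terms $\Re(c\,z_i\wedge z_j\wedge\bar z_l)$ with $i<j<l$ and $\lambda_i+\lambda_j=\lambda_l$. With the plus sign in \eqref{lambda}, only $(i,j,l)=(1,2,3)$ is possible. With the minus sign, $(2,3,4)$ is impossible, and the triples $(1,2,3)$, $(1,2,4)$, $(1,3,4)$ require respectively
$$\lambda_3=\lambda_1+\lambda_2,\qquad\lambda_3=2\lambda_1,\qquad\lambda_2=2\lambda_1 .$$
These cannot all hold. If only one triple occurs in $\tau$, or two triples one of which is $(1,2,4)$, then $\tau$ is the real part of a decomposable complex form and $\ker\tau$ is a plane. Therefore
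$$(\lambda_1,\dots,\lambda_4)=\lambda_1(1,2,3,4),\qquad\tau=\Re(c\,z_1\wedge z_2\wedge\bar z_3+c'z_1\wedge z_3\wedge\bar z_4).$$

As this holds for every invertible $A\in\ft$, we have $\dim\ft=1$. A representation of $\su(2)$ without zero weight has only odd weights, so it has no two weights in the ratio $1:2$. Thus $\hol=\R A$ and $R=sA\otimes A$ for some function $s$. Since $\tau(P_2,P_2,\cdot)=\tau(P_2,P_4,\cdot)=0$, the form $Q(\tau)$ vanishes on $P_2\oplus P_4$, whereas $A\wedge A$ does not. So \eqref{bianchi} gives $s=0$ and $\hol=0$, a contradiction.
\end{proof}

From now until the end of Section~\ref{s7} we may therefore assume that $n:=\dim M\in\{7,8\}$ and that $\hol\subset\gg_2$ acts on $V=\R^{n-7}\oplus\R^7$. For $n=8$, we denote by $\xi_0$ a unit parallel vector field orthogonal to $\R^7$. For $n=7$, terms containing $\xi_0$ are to be omitted. Let $d\in\{0,1,3,7\}$ be the dimension of the fixed space of $\hol$ in $\R^7$.

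The converse statements in Theorems~\ref{g2} and~\ref{spin7} follow from \S\ref{special} and Lemmas~\ref{kahler} and~\ref{gray}, except for Theorem~\ref{spin7}\,(5), which is treated in Lemma~\ref{ad}.

\section{The case $d=1$}\label{s5}

Here $V=U\oplus\C^3$, where $U$ is trivial of dimension $q=n-6\le2$, and $\hol\subset\su(3)$ fixes no non-zero vector of $\C^3$. Hence $\tau(U,U,\cdot)=0$, and $M=N(\gamma_1,\dots,\gamma_q)$ by Lemma~\ref{extension}. Since $\Lambda^{(2,0)+(0,2)}\cong\C^3$ has no invariant element, the $\gamma_a$ are of type $(1,1)$. So $J$ descends to a parallel structure on $N$. If $\sigma=0$, Lemma~\ref{kahler} gives Theorem~\ref{g2}\,(4) or Theorem~\ref{spin7}\,(3). Assume now that $\sigma\ne0$.

\subsection{The case where $\hol$ contains an element invertible on $\C^3$}\label{inv}
Let $ia_1,ia_2,ia_3$ be its eigenvalues, with $a_1+a_2+a_3=0$. Up to sign, its eigenvalues on $\Lambda^{2,1}$ are $ia_j$ and $2ia_j$, which are non-zero. Thus $\sigma$ is of type $(3,0)+(0,3)$, and $N$ is a Gray manifold. For $n=7$, Lemma~\ref{gray} gives Theorem~\ref{g2}\,(6). For $n=8$ it gives Theorem~\ref{spin7}\,(4) if $\gamma_1,\gamma_2$ are independent. Otherwise a rotation of $U$ makes $\gamma_2$ vanish, and we are in Theorem~\ref{spin7}\,(2).

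\subsection{The remaining case}
A Cartan subalgebra of $\hol$ is now contained in a union of three lines, so $\hol$ has rank one. Having no fixed vector in $\C^3$, it is the algebra $\so(3)$ of \S\ref{special}. Its invariant $2$-forms on $\C^3$ are the multiples of $J$, so $(\gamma_a)_*\sigma=0$ forces $\gamma_a=0$. Moreover $\sigma=\sigma_p$ for some $p$, and $R=R_p$ by \eqref{bianchi}. Thus $M$ is locally $\R^{n-6}\times N_p$.

\section{The case $d=0$}\label{s6}

If $\hol$ is $\gg_2$ or $\so_{ir}(3)$, then $\tau=\lambda\f$ by \S\ref{subalg}. This gives cases (1) and (2) of Theorem~\ref{g2}, or their products with $\R$.

Otherwise $\su_c(2)\subset\hol\subset\su(2)\oplus\su_c(2)$. The group generated by $\su_c(2)$ contains the element acting as $-1$ on $\H$ and trivially on $\V$. As $\su_c(2)$-modules, $\Lambda^+\H\cong\V$, while $\Lambda^-\H$ is trivial. Therefore
\begin{equation}\label{tauxy}
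\tau=x\,\xi_{123}+y\sum\xi_i\wedge\beta_i+\xi_0\wedge\eta,\qquad x,y\in\R,\quad\eta\in\Lambda^-\H .
\end{equation}
The next lemma concludes this case, and will be used again in Section~\ref{s7}. The idea of flattening $\V$ by changing the torsion comes from \cite[\S6]{MSe25}.

\begin{elem}\label{ad}
Assume that $\hol\subset\su(2)\oplus\su_c(2)$ and that $\tau$ is given by \eqref{tauxy}. If $y=0$, then $\hol\subset\su(2)$. If $y\neq0$, then $M$ is locally as in Theorem~\ref{g2}\,{\rm(3)}, or as in Theorem~\ref{spin7}\,{\rm(2)} or {\rm(5)}. Conversely, the geometries in Theorem~\ref{spin7}\,{\rm(5)} have $\hol\subset\gg_2$.
\end{elem}
\begin{proof}
Write $R=\sum r_{il}\,C_i\otimes C_l+\sum(C_i\otimes\eta_i+\eta_i\otimes C_i)+R^-$, with $\eta_i\in\Lambda^-\H$ and $R^-\in S^2\Lambda^-\H$. We compare the components in $\Lambda^2\V\otimes\Lambda^2\H$ of the two sides of $b(R)=4Q(\tau)$. The vectors of $\V$ contribute $2xy\sum\xi_{jk}\wedge\beta_i$ to $Q(\tau)$. Those of $\H$ contribute $4y^2\sum\xi_{jk}\wedge\beta_i$, as follows from the identity $\sum_eAe\wedge A'e=[A,A']$ for skew-symmetric $A,A'$. Hence
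$$-4\sum_i\xi_{jk}\wedge\Big(\sum_lr_{il}\beta_l+\eta_i\Big)=8y(x+2y)\sum_i\xi_{jk}\wedge\beta_i .$$
With $\lambda:=-2(x+2y)$, this means that
\begin{equation}\label{Rad}
R=\lambda y\sum C_i\otimes C_i+R^- .
\end{equation}
This proves the first claim. Assume now that $y\ne0$.

Let $n=7$. Put $L:=\lambda\xi_{123}$ and $\tilde\tau:=\tau+L$. Since $L$ is $\nt$-parallel, the curvature of $\nabla^{\tilde\tau}$ is $R(X\wedge Y)+L_{T(X,Y)}+[L_X,L_Y]$. On $\V$ this equals
$$\sum_i\big(-2\lambda y\,C_i+2\lambda(x\xi_{jk}+y\beta_i)+\lambda^2\xi_{jk}\big)\otimes\xi_{jk}=\lambda(4y+2x+\lambda)\sum_i\xi_{jk}\otimes\xi_{jk}=0 .$$
So we can choose the $\xi_i$ to be $\nabla^{\tilde\tau}$-parallel. By Lemma~\ref{basic} they are Killing, with $d\xi_i=2y\beta_i-2(x+4y)\xi_{jk}$. This is a $3$-$(\alpha,\delta)$-Sasaki structure with $\alpha=y$ and $\delta=x+4y$, and $\tau$ is its canonical torsion form.

Let $n=8$. Then $M=S(\eta)$ by Lemma~\ref{extension}. Since $\eta$ annihilates $\f$ and $\xi_{123}$, these forms descend to parallel forms on $S$. So $S$ is $3$-$(\alpha,\delta)$-Sasaki by the previous step. By \eqref{sub}, the parallel sections of $\Lambda^-\H$ over $S$ are exactly the lifts of the parallel anti-self-dual forms of its $4$-dimensional base. If $\eta\ne0$, this base is K\"ahler--Einstein for the opposite orientation, and its Bochner tensor $W^+$ vanishes. It therefore has constant holomorphic sectional curvature. Conversely, over such a base the K\"ahler form lifts to a parallel form on $S$ which annihilates $\f$ and the torsion. Hence $S(\eta)$ is defined and $\f$ is parallel on it.
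\end{proof}

\section{The case $d\ge3$}\label{s7}

\subsection{The case $d=3$}\label{d3}
Now $V=U\oplus\H$, with $U$ trivial of dimension $n-4$ and $0\ne\hol\subset\Lambda^-\H$. As $\hol$ contains a complex structure of $\H$, invariant forms have even degree in $\H$. We can thus choose a parallel orthonormal frame $(\xi_a)$ of $U$, with $a\in\{1,2,3\}$ or $a\in\{0,1,2,3\}$, such that
$$\tau=x\,\xi_{123}+\sum_a\xi_a\wedge\gamma_a,\qquad\gamma_a\in\Lambda^2\H .$$
The equations $(\tau_{\xi_a})_*\tau=0$ read
$$[\gamma_i,\gamma_j]=x\gamma_k,\qquad[\gamma_0,\gamma_i]=0 .$$
Note that all sections of $\Lambda^+\H$ with constant coefficients in a standard parallel frame are parallel, since $\hol$ acts trivially on $\Lambda^+\H$.

If $x=0$, the $\gamma_a$ span an abelian subalgebra of $\so(4)$. It has dimension at most $2$ and commutes with some complex structure in $\Lambda^+\H$. By Lemmas~\ref{extension} and~\ref{kahler}, $M$ is the product of $\R^{n-6}$ with a K\"ahler--Einstein extension of type $(2,2)$.

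If $x\ne0$ and $\gamma_1=\gamma_2=\gamma_3=0$, choose a parallel complex structure $J_\H\in\Lambda^+\H$ commuting with $\gamma_0$. We apply Lemmas~\ref{extension} and~\ref{kahler} to the vector fields $\xi_0,\xi_1$ and to $J=\xi_{23}+J_\H$. They show that $M$ is a K\"ahler--Einstein extension of type $(3,n-6)$.

Finally, let $x\ne0$ and let some $\gamma_i$ be non-zero. The anti-self-dual parts of the $\gamma_i$ commute with $\hol\neq0$, hence with each other. So they vanish, and $\beta_i:=-\frac2x\gamma_i$ is a standard triple. Since $\gamma_0$ commutes with it, $\gamma_0\in\Lambda^-\H$. Lemma~\ref{ad} applies with $y=-x/2$.

\subsection{The case $d=7$}\label{d7}
Here $R=0$, so $Q(\tau)=0$. This is the Jacobi identity for $T$, and $V$ becomes a compact Lie algebra with an invariant metric. For dimensional reasons it is $\su(3)$, or a sum of an abelian algebra and at most two copies of $\su(2)$.

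In the latter case $\tau=x_1e_{123}+x_2e_{456}$ in a parallel frame. Lemmas~\ref{extension} and~\ref{kahler}, applied to $e_1,e_4$ and $J=e_{23}+e_{56}$, show that $M$ is the product of $\R^{n-6}$ with a K\"ahler--Einstein extension of type $(2,2)$.

If $V=\su(3)$, let $\xi_1,\xi_2$ span a Cartan subalgebra. Then $M=N(\gamma_1,\gamma_2)$ with $\sigma\ne0$. Orient the three root planes by roots with sum zero. For the resulting complex structure, $\gamma_1$ and $\gamma_2$ span a Cartan subalgebra of $\su(3)$ which annihilates $\sigma$. As in \S\ref{inv}, $N$ is a Gray manifold and we obtain Theorem~\ref{spin7}\,(4).

This completes the proofs of Theorems~\ref{g2} and~\ref{spin7}.

\begin{ere}\label{su3}
The same arguments apply to $n=6$ and $\hol\subset\su(3)$. One takes $q=0$ in Section~\ref{s5}, $\dim U=2$ and $x=0$ in \S\ref{d3}, and the first case of \S\ref{d7}. Such a geometry is therefore locally a Calabi--Yau manifold with $\tau=0$, a Gray manifold, a space $N_p$, or a K\"ahler--Einstein extension of type $(2,2)$.
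\end{ere}

\begin{proof}[Proof of Corollary~\ref{AS}]
In an extension, the $\gamma_a$ commute with the holonomy algebra of $N$, so they annihilate $R^\sigma$. By \eqref{curv}, $R^\tau$ is parallel if and only if $R^\sigma$ is. This settles (4) and (5), and reduces (6) to Gray manifolds. In (7) the curvature is parallel by construction. In (1), a Ricci-flat locally symmetric space is flat, and so belongs to (4).

In (3), it follows from \eqref{sub} that the term $R^-$ of \eqref{Rad} is the lift of the curvature of $\Lambda^-$ of the base. Hence $R^\tau$ is parallel if and only if the base is locally symmetric. The locally symmetric Einstein $4$-manifolds with $W^+=0$ are the five listed. In the same way, a twistor space with parallel curvature has base $S^4$ or $\C\mathrm P^2$, and is $\C\mathrm P^3$ or $F$.

By \S\ref{special}, it remains to consider Gray manifolds with $\hol=\su(3)$ and nearly parallel manifolds with $\hol=\gg_2$. A parallel $R$ is then a multiple of the projection onto the simple algebra $\hol$. The multiple is fixed by \eqref{bianchi}, since $Q(\tau)\neq0$. So the geometry is unique up to scale, and it is $S^6$ or $\Spin(7)/\G_2$. Conversely, the canonical connections of the homogeneous Gray and nearly parallel spaces listed are their canonical homogeneous connections \cite[\S2]{MS24}.
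\end{proof}

\section{The case of arbitrary holonomy}\label{s8}

For a $1$-form $\vartheta$ with values in a Lie algebra we write $F_\vartheta(X,Y):=d\vartheta(X,Y)+[\vartheta X,\vartheta Y]$.

\subsection{Twisted products}\label{tw}
Let $\gg$ be a Lie algebra with an invariant non-degenerate symmetric bilinear form $B$. Let $\kk\subset\gg$ be a subalgebra such that $B$ is positive definite on $\mm:=\kk^\perp$. Denote by $G$ the simply connected group of $\gg$ and by $K$ the connected subgroup of $\kk$. Quotients by $K$ are local leaf spaces, so $K$ need not be closed.

Let $N=N_1\times\dots\times N_r$ be a Riemannian product in which each factor carries a parallel subbundle $E_j\subset\Lambda^2\T N_j$ of one of two kinds.
\begin{itemize}
\item \emph{K\"ahler:} $E_j$ is spanned by a parallel complex structure.
\item \emph{Quaternionic:} $\dim N_j=4m_j\geq4$, $E_j$ is a quaternionic structure, and the curvature operator acts on $E_j$ as $-s_j\Id$ for a constant $s_j$.
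\end{itemize}
The second condition says that $N_j$ is quaternion-K\"ahler of scalar curvature $4(m_j+2)s_j$. For $m_j=1$ this means anti-self-dual Einstein. The locally hyperk\"ahler case $s_j=0$ is allowed.

Fix Euclidean models $W_j$ of $\T N_j$ and $\zz_j\subset\so(W_j)$ of $E_j$, so that $\zz_j$ is $\uu(1)$ or $\sp(1)$. Put $W=\bigoplus W_j$ and $\zz=\bigoplus\zz_j$, and let $\zz'$ be the sum of the quaternionic $\zz_j$. For $X,Y\in W$, let $\Omega(X,Y)$ be the orthogonal projection of $X\wedge Y$ to $\zz$. Through any $W$-valued $1$-form, $\Omega=\sum\Omega_j$ becomes a $\zz$-valued $2$-form.

A local orthonormal coframe $\theta^N:\T N\to W$ is \emph{adapted} if it identifies these structures with their models. Its Levi-Civita connection form $\phi$ is the sum of a $\zz'$-valued form $a=\sum a_j$ and a form commuting with $\zz$. For quaternionic $j$, the curvature condition reads $F_{a_j}=-s_j\Omega_j$.

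Let $\rho=(\rho_j):\gg\to\zz$ be a homomorphism, and define $\rho^*:\zz\to\gg$ by $B(\rho^*z,v)=\la z,\rho v\ra$. The invariance of $B$ gives
\begin{equation}\label{equiv}
[v,\rho^*z]=\rho^*[\rho v,z]\qquad(v\in\gg,\ z\in\zz).
\end{equation}
Assume that each $\rho_j$ is onto, and that the quaternionic $\rho_j$ have pairwise distinct kernels. Then the component $\rho':\gg\to\zz'$ is onto. For quaternionic $j$, Schur's lemma and \eqref{equiv} show that $\rho_j\rho_l^*=0$ for $l\ne j$, and that $\rho_j\rho_j^*$ is a scalar.

\begin{ede}
Such a homomorphism $\rho$ is a \emph{twisting} if $\rho_j\rho_j^*=s_j\Id$ for each quaternionic $j$. A \emph{potential} for an adapted coframe is a local form $\A\in\Omega^1(N,\gg)$ with
$$\rho'\A=a,\qquad F_\A=-\rho^*\Omega .$$
\end{ede}

\begin{elem}\label{potential}
For every twisting, potentials exist locally. Any two of them, possibly for different coframes, are locally related by a gauge transformation $\A\mapsto\Ad_{v^{-1}}\A+v^{-1}dv$ with $v:N\to G$.
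\end{elem}
\begin{proof}
The gauge transformation by $v$ maps potentials for $\theta^N$ to potentials for $\rho(v)^{-1}\theta^N$. Since $\rho'$ is onto, two adapted coframes differ locally by some $\rho(v)$ and a map commuting with $\zz$. The latter changes neither $a$ nor $\Omega$. So it suffices to treat one coframe, and we choose it with $a_j=0$ whenever $j$ is quaternionic with $s_j=0$.

For these $j$, and for K\"ahler $j$, the form $\Omega_j$ is closed, and we pick $\zeta_j$ with $d\zeta_j=-\Omega_j$. For the other $j$ we put $\zeta_j=a_j/s_j$. By \eqref{equiv}, the images of the $\rho_j^*$ commute with each other. For quaternionic $j$ we have $[\rho_j^*z,\rho_j^*z']=s_j\rho_j^*[z,z']$, and for K\"ahler $j$ the image is central. Hence $\A=\sum\rho_j^*\zeta_j$ is a potential.

Let $\A'$ be another one, and let $G'$ be the connected subgroup with Lie algebra $\ker\rho'$. On $N\times G'$ the form $\mu=\Ad_{v^{-1}}\A+v^{-1}dv-\A'$ takes values in $\ker\rho'$. By \eqref{equiv}, $G'$ fixes the image of $\rho^*$. So the two forms whose difference is $\mu$ have the same curvature, and $d\mu\equiv0$ modulo $\mu$. By the Frobenius theorem, $\mu$ vanishes on the graph of some local map $v:N\to G'$.
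\end{proof}

Given a potential, consider on $N\times G$ the form
$$\vartheta:=\Ad_{u^{-1}}\A+u^{-1}du=\kappa+\theta_0,$$
where $u\in G$, and $\kappa$ and $\theta_0$ are the components in $\kk$ and $\mm$. The tensors
\begin{equation}\label{twisted}
\begin{split}
g&:=g^N+B(\theta_0,\theta_0),\\
2\tau(X,Y,Z)&:=-B([\theta_0X,\theta_0Y],\theta_0Z)+\cyc_{XYZ}B(\theta_0X,F_\vartheta(Y,Z))
\end{split}
\end{equation}
descend to the quotient by the right action of $K$. We call the result the \emph{twisted product} $N\times_\rho G/K$. By Lemma~\ref{potential}, it does not depend locally on the potential.

\begin{epr}\label{converse}
A twisted product has parallel skew-symmetric torsion.
\end{epr}
\begin{proof}
Identify it with $N\times\Sigma$, where $\Sigma\subset G$ is a local slice for $K$. Put $\theta_W:=\rho(u)^{-1}\theta^N$, so that $\theta_0+\theta_W$ is an orthonormal coframe with values in $\mm\oplus W$. The form $\phi':=\phi-\rho\A$ commutes with $\zz$. Computing $\Omega$ with $\theta_W$, we get
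\begin{equation}\label{structure}
F_\vartheta=-\rho^*\Omega,\qquad d\theta_W+(\phi'+\rho\vartheta)\wedge\theta_W=0 .
\end{equation}
Let $\kk$ act on $\mm\oplus W$ by $\mathrm{ad}\oplus\rho$, and consider the metric connection with connection form $\phi'+\kappa$. By \eqref{structure}, its torsion is given for $v,w\in\mm$ and $X,Y\in W$ by
$$T(v,w)=-[v,w]_\mm,\qquad T(v,X)=-\rho(v)X,\qquad T(X,Y)=-(\rho^*\Omega(X,Y))_\mm .$$
This is the $3$-form $2\tau$. It has constant coefficients, and it is annihilated by $\kk$ and by the values of $\phi'$. Hence it is parallel.
\end{proof}

For example, an abelian $\gg$ with $\kk=0$ gives the extensions of products of K\"ahler manifolds. The pair $(\gg,\kk)=(\sp(1),\uu(1))$ gives the nearly K\"ahler twistor spaces.

\subsection{Proof of Theorem~\ref{general}}
The converse statement is given by Proposition~\ref{converse} and \S\ref{special}. For the direct statement we use Berger's theorem in its algebraic form \cite{B55}, see also \cite{Br00}.

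\medskip
\noindent\emph{Let $\bb\subset\so(E)$ be irreducible and spanned by the images of the elements of $\K(\bb)$. If $E\otimes\K(\bb)$ contains a non-zero element satisfying the second Bianchi identity, then $\bb$ is one of $\so(m)$, $\uu(m)$, $\su(m)$, $\sp(m)$, $\sp(m)\oplus\sp(1)$, $\gg_2$, $\spin(7)$, $\spin(9)$, in its holonomy representation.}
\medskip

Among these algebras, only $\so(3)$, $\su(3)$ and $\gg_2$ fix a non-zero $3$-form. Only $\uu(m)$, $\su(m)$ and $\sp(m)$ fix a non-zero $2$-form, where $\so(2)=\uu(1)$.

We may assume that $M$ is simply connected and, by induction on the dimension, indecomposable. Let $P$ be the holonomy bundle, and $\hh=\hol\subset\so(V)$ the Lie algebra of its structure group $H$. We view $R$ as a function $P\to S^2\hh$.

\subsubsection{The non-parallel part of the curvature}
We refine the splitting of the curvature introduced in \cite{CS04}. The affine hull of $R(P)$ is $H$-invariant. Its point $\bar R$ of smallest norm is therefore $H$-invariant, and $b(\bar R)=4Q(\tau)$. The direction $\mathcal W$ of this affine space is a submodule of $\K(\hh)$. So the images of the elements of $\mathcal W$ span an ideal $\bb$ of $\hh$. Decompose
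$$V=V_0\oplus W,\qquad W=V_1\oplus\dots\oplus V_r,$$
where $V_0$ is the fixed space of $\bb$ and the $V_j$, $j\ge1$, are $\bb$-irreducible.

Let $S\in\mathcal W$. By symmetry, $S$ vanishes on $V_0\wedge V$ and on $V_j\wedge V_l$ for $j\ne l$. By the Bianchi identity, $S(\Lambda^2V_j)$ acts trivially on $V_j^\perp$. Hence $S=\sum S_j$ with $S_j\in\K(\bb_j)$, where $\bb_j:=\bb\cap\so(V_j)$, and $\bb=\bigoplus\bb_j$. In particular the $V_j$ are pairwise non-isomorphic, and thus $H$-invariant.

Write $R=\bar R+\sum S_j$ on $P$. By the definition of $\bb$, no $S_j$ is constant. Since any two points of $P$ are joined by a horizontal curve, $\nt S_j\ne0$ somewhere. By \eqref{bianchi}, $\nt S_j$ satisfies the second Bianchi identity, which also forces $\nt_XS_j=0$ for $X\perp V_j$. So each $\bb_j$ is in Berger's list.

\subsubsection{The torsion}
As $\tau$ is $\bb$-invariant, we have
$$\tau=\tau_0+\sum_{j\ge1}(\tau_j+\tau_j'),\qquad\tau_j\in\Lambda^3V_j\ \ (j\ge0),\qquad\tau_j'\in V_0\otimes(\Lambda^2V_j)^{\bb_j}.$$
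If $V=V_1$, then either $\tau=0$, or $\bb$ is $\so(3)$, $\su(3)$ or $\gg_2$. In the latter cases $\bb$ is the full stabilizer of $\tau$, so $\hh=\bb$. These are the types (1)--(4).

Otherwise all $\tau_j'$ are non-zero, by indecomposability. So each $\bb_j$ is $\uu(m)$, $\su(m)$ or $\sp(m)$. We claim that $\tau_j=0$ for $j\ge1$. This is clear unless $\bb_j=\su(3)$. In that case $\tau_j'=\xi\wedge J_j$ with $0\ne\xi\in V_0$, and both $J_j$ and $\xi$ are $H$-invariant. The endomorphism $\tau_\xi$ preserves all summands and restricts to $|\xi|^2J_j$ on $V_j$. Lemma~\ref{basic} then gives $(J_j)_*\tau_j=0$, so $\tau_j=0$.

\subsubsection{The algebraic data}
Let $\cc$ be the centralizer of $\bb$ in $\hh$, so that $\hh=[\bb,\bb]\oplus\cc$. The equivariant map $\bar R$ preserves both summands. Let $\bar R_\cc$ be its component in $S^2\cc$, and let $\kk$ be the image of $\bar R_\cc$, which is an ideal of $\hh$. By the Ambrose--Singer holonomy theorem,
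\begin{equation}\label{hol}
\hh=\bb+\kk .
\end{equation}

In the Lie algebra $\hh\oplus V$ defined by \eqref{nomizu} for $(\tau,\bar R)$, the subspace $\gg:=\kk\oplus V_0$ is a subalgebra. It commutes with $\bb$ and preserves each $V_j$. We obtain representations $\rho_j:\gg\to\so(V_j)$, given by
$$\rho_j(A+v)=(A-2\tau_v)|_{V_j}\qquad(A\in\kk,\ v\in V_0).$$
They are non-zero, as $\tau_j'\neq0$, and they commute with $\bb_j$. By Schur's lemma, $\zz_j:=\rho_j(\gg)$ is spanned by a complex structure or is a quaternionic structure. We merge the quaternionic summands for which $\rho_j$ has the same kernel, and let $\zz_j$ act diagonally on their sum. This gives $W=\bigoplus W_j$ and $\rho:\gg\to\zz$ as in \S\ref{tw}, with $[\zz,\bb]=0$.

Following Kostant \cite{K56}, define $B$ on $\gg$ by $B|_{V_0}=g$, $B(\kk,V_0)=0$, and
$$B(\bar R_\cc\beta,A)=-\la\beta,A\ra\qquad(\beta\in\Lambda^2V,\ A\in\kk).$$
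This form is symmetric, non-degenerate and $\kk$-invariant. It is $\gg$-invariant because $\tau$ is skew-symmetric and $B([v,w],A)=\la Av,w\ra$ for $v,w\in V_0$. Thus $\mm=V_0$. Pairing with $\kk$ and with $V_0$ also shows that
\begin{equation}\label{adjoint}
\rho^*\Omega(X,Y)=-\bar R_\cc(X\wedge Y)-2\tau_XY\qquad(X,Y\in W).
\end{equation}

\subsubsection{The structure equations}
Choose a local section of $P$, with coframe $\theta=\theta_0+\theta_W$ and connection form $\varpi$. We claim that there is a local $\kk$-valued form $\kappa$ such that $\phi':=\varpi-\kappa$ is $\bb$-valued and $F_\kappa(X,Y)=\bar R_\cc(\theta X\wedge\theta Y)$.

The ideal $\mathfrak n:=\kk\cap\bb$ is abelian, hence central in $\hh$. If $\kk'$ is its orthogonal complement in $\kk$, then $\hh=\bb\oplus\kk'$ by \eqref{hol}. Since $R-\bar R_\cc$ is $\bb$-valued, the $\kk'$-component of $\varpi$ has the required curvature in $\kk'$. The components of $\bar R_\cc$ along $\mathfrak n$ are the $2$-forms $\bar R_\cc(Z)$, $Z\in\mathfrak n$. These are invariant elements of $\hh$, so they are parallel and annihilate $\tau$. By Lemma~\ref{basic} they are closed. Taking local primitives as the $\mathfrak n$-component of $\kappa$ proves the claim.

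As in \cite[\S4]{CMS21}, we now combine $\kappa$ and $\theta_0$ into a single $\gg$-valued form $\vartheta:=\kappa+\theta_0$. Recall that $d\theta+\varpi\wedge\theta=T$. Writing $X=X_0+X_W$ for $\theta X$, the $V_0$-component of this equation gives
\begin{align*}
F_\vartheta(X,Y)&=\bar R_\cc(X\wedge Y)+2(\tau_XY)_0+[X_0,Y_0]\\
&=\bar R_\cc(X_W\wedge Y_W)+2\tau_{X_W}Y_W=-\rho^*\Omega(X_W,Y_W),
\end{align*}
by \eqref{nomizu} and \eqref{adjoint}. The $W$-component of $T$ is $-\rho(\theta_0)\wedge\theta_W$. So both equations \eqref{structure} hold on $M$. Moreover, $\tau$ is expressed through $\vartheta$ by the second formula of \eqref{twisted}.

\subsubsection{Integration}
By the second equation of \eqref{structure}, $\ker\theta_W$ is integrable and $|\theta_W|^2$ descends to a metric $g^N$ on the local leaf space $N$. Let $\pi:M\to N$ be the projection, and identify $N$ with a local transversal. Then $\theta_W|_N$ is an orthonormal coframe of $g^N$. Its Levi-Civita connection form is $\phi'+\rho\A$, where $\A:=\vartheta|_N$.

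This form takes values in $\bb+\zz$, which preserves each $W_j$ and normalizes each $\zz_j$. By the de Rham theorem, $N$ is a product of factors $N_j$ carrying parallel bundles $E_j$, and the coframe is adapted. Moreover $a=\rho'\A$ and $F_\A=-\rho^*\Omega$. For quaternionic $j$ it follows that $F_{a_j}=-\rho_j\rho_j^*\Omega_j$. Thus $N_j$ is quaternion-K\"ahler, $\rho$ is a twisting, and $\A$ is a potential.

The form $F_\vartheta$ vanishes when contracted with a vector tangent to a leaf. So there is a unique local map $u:M\to G$, equal to the identity element on the transversal, such that $\vartheta=u^{-1}du$ along the leaves. The form $\vartheta':=\Ad_u(\vartheta-u^{-1}du)$ and its curvature $\Ad_uF_\vartheta$ both vanish when contracted with such vectors. Hence $\vartheta'$ is basic, and restricting to the transversal gives $\vartheta'=\pi^*\A$. Therefore
$$\vartheta=\Ad_{u^{-1}}\pi^*\A+u^{-1}du .$$
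The map $(\pi,u):M\to N\times G$ thus pulls back the tensors \eqref{twisted} to $g$ and $\tau$. It induces an isometric immersion $M\to N\times_\rho G/K$ between manifolds of the same dimension, which is the required local isomorphism. \qed

\begin{ere}
Formula \eqref{hol} computes the holonomy of the twisted products obtained in the proof. It makes the existence of parallel spinors an algebraic question in every dimension: they correspond to the $\kk$-invariant elements in the space of $\bb$-invariant spinors. If there is one, no $\bb_j$ is $\uu(m)$. Then $\bb\perp\zz$, so the $\zz$-component of the curvature of $N$ is $-\rho\rho^*\Omega$, and all K\"ahler factors are Einstein. This is the general form of condition \eqref{KE}.
\end{ere}

\end{document}
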